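\documentclass[11pt]{article}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Rc}{Rc}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\tr}{tr}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\eps}{\varepsilon}
\newcommand{\hM}{\hat M}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}
\numberwithin{equation}{section}
\title{Global dynamical stability of flat metrics in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove a global version, for flat manifolds of any dimension, of the dynamical stability theorem of Haslhofer and M\"uller: an immortal Ricci flow either converges exponentially to a flat metric, or its volume grows at least linearly. Nothing is assumed about the initial metric, the curvature or the diameter. The result holds on every manifold that virtually dominates a torus, and in this class the linear rate is optimal. We also show that Lott's three-dimensional convergence theorem does not extend to Ricci-flat manifolds of any dimension $n\geq5$.
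\end{abstract}

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\geq 3$. The Ricci-flat metrics on $M$ are the stationary solutions of the Ricci flow
\begin{equation}\label{eq.RF}
\partial_t g(t)=-2\Rc_{g(t)},
\end{equation}
and one would like to know which solutions they attract. The local answer was given by Haslhofer and M\"uller \cite{HM}, after work of Guenther--Isenberg--Knopf \cite{GIK}, Sesum \cite{Se} and Haslhofer \cite{Has}: a Ricci-flat metric is dynamically stable exactly when it locally maximizes Perelman's $\lambda$-functional. Related theorems treat other Einstein metrics, rough perturbations and noncompact manifolds, see e.g.\ \cite{Kr,KL,SW}. In all of them the flow starts close to the given metric.

Much less is known about flows that start far away. Such flows can become singular, so the natural question concerns \emph{immortal} flows, those defined for all $t\geq0$. Lott \cite{L2} recently proved that every immortal flow on a flat three-manifold converges exponentially to a flat metric. In dimension three one has Bamler's bound $|\Rm|\leq C/t$ \cite{B1}. There is no such general bound in higher dimensions, where long-time results such as \cite{Hi,Hu} assume control of both curvature and diameter. In this article we determine the basin of attraction of the flat metrics in every dimension in terms of the volume $V(t)=\vol(M,g(t))$ alone.

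\begin{thm}[Global dynamical stability]\label{thm.main}
Suppose that $M$ admits a flat metric or, more generally, that some finite oriented cover of $M$ has a map of nonzero degree to $T^n$. Then every immortal Ricci flow on $M$ satisfies exactly one of the following:
\begin{enumerate}
\item[(i)] $g(t)$ converges exponentially fast, in every $C^k$-norm, to a flat metric;
\item[(ii)] $V(t)\geq ct$ for some $c>0$ and all $t$.
\end{enumerate}
\end{thm}

No diffeomorphisms are needed in (i). The rate in (ii) is optimal: if $\Sigma$ is an oriented hyperbolic surface, then $\Sigma\times T^{n-2}$ maps to $T^n$ with degree one, and the product flow has linear volume growth.

Theorem \ref{thm.main} follows from a finite-time criterion whose constant depends only on the dimension. We call a flow \emph{normalized} if $M$ is oriented and we are given a smooth $1$-Lipschitz map
\[
f:(M,g(0))\to\RR^n/\Gamma
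\]
of nonzero degree, surjective on $\pi_1$, where $\Gamma$ is a lattice whose nonzero vectors have length at least $1$. Any smooth map of nonzero degree to a torus can be normalized by lifting it to a finite cover of the torus and rescaling. Put
\[
A(t)=\max_{\xi\in(\RR^n)^*,\,|\xi|=1}\ \inf\Big\{\int_M|\omega|\,dV_{g(t)}\ :\ d\omega=0,\ [\omega]=[f^*\xi]\Big\}.
\]
The infimum is at most the area of any hypersurface Poincar\'e dual to $f^*\xi$.

\begin{thm}[Uniform convergence criterion]\label{thm.crit}
There is $\eps=\eps(n)>0$ with the following property. Let $g(t)$, $t\in[0,T]$, be a normalized Ricci flow, and suppose that
\begin{enumerate}
\item[(a)] $V(T/2)\leq\eps T$, or
\item[(b)] for all $t\in[T/2,T]$,
\begin{equation}\label{eq.hyp}
A(t)\leq\eps t\qquad\text{and}\qquad\sup_{x\in M}\vol_{g(t)}B_{g(t)}(x,\sqrt t)\leq\eps t^{n/2}.
\end{equation}
\end{enumerate}
Then the flow extends to $[0,\infty)$ and converges exponentially fast, in every $C^k$-norm, to a flat metric. Moreover, $M$ is diffeomorphic to $T^n$.
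\end{thm}

On $T^3$, condition (b) holds automatically at late times, as we explain in Section \ref{sec.3}. So Theorem \ref{thm.crit} contains the flat case of Lott's theorem. For Ricci-flat manifolds of higher dimension, some hypothesis on the flow is necessary.

\begin{thm}[Failure of unconditional stability]\label{thm.fail}
Let $n\geq5$. The manifold $K3\times T^{n-4}$ carries a Ricci-flat metric that is a global maximizer of $\lambda$. It also carries an immortal Ricci flow with $V(t)=V(0)+ct$ for some $c>0$.
\end{thm}

\begin{rem}
We do not decide whether alternative (ii) occurs on $T^n$ itself for $n\geq4$. Excluding it would rule out Einstein metrics of negative scalar curvature on $T^n$, which to our knowledge is an open problem for $n\geq5$. Nor do we prove an analogue of Theorem \ref{thm.main} for nonflat Ricci-flat manifolds. By Theorem \ref{thm.fail}, no rate better than linear could hold for all of them.
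\end{rem}

The main step is an a priori curvature estimate. Let $\hM\to M$ be the covering with deck group $\Gamma$ determined by $f$.

\begin{thm}[Type III estimate]\label{thm.III}
There are $\eps,C>0$, depending only on $n$, such that every normalized flow satisfying \eqref{eq.hyp} on $[T/2,T]$ extends to $[0,\infty)$, with
\[
|\Rm_{g(t)}|\leq C/t,\qquad\inj(\hM,g(t))\geq\sqrt t/C\qquad\text{for }t\geq T.
\]
Moreover, there are linearly independent $\gamma_1,\dots,\gamma_{n-1}\in\Gamma$ with $d_{g(t)}(x,\gamma_jx)\leq\sqrt T$ for all $x\in\hM$ and $t\geq T$.
\end{thm}

Although $M$ is very collapsed at scale $\sqrt t$, a theorem of Guth \cite{Gu} provides one noncollapsed ball in $\hM$. (For a use of this fact under a lower Ricci bound, see \cite{Za}.) Near that ball, counting lattice points shows that the $\Gamma$-orbits look at least $(n-1)$-dimensional. A point of high curvature would therefore produce a set of such points of parabolic codimension three, which Bamler's codimension four estimate \cite{B3} forbids. The orbits also restore the volume bound with a dimensional constant, so the estimate spreads over all of $\hM$. A maximum principle for displacement functions then carries it forward in time.

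We also use the monotonicity of Ilmanen--Knopf \cite{IK} and the lemma behind Gromov's bound for the first Betti number \cite{Gr}. In the last step we view the orbit metrics of a blowdown limit as a harmonic map heat flow, as in Lott \cite{L1} and Lott--Sesum \cite{LS}. The use of $h$-cobordisms in Theorem \ref{thm.fail} follows Catanese--LeBrun \cite{CL}.

\section{The Type III estimate}

In this section the flow is normalized, and points, balls and distances refer to $\hM$ unless stated otherwise. The letters $c,C$ denote positive constants that depend only on $n$ and on any displayed arguments. We write $\Box=\partial_t-\Delta$ and
\[
\ell_\gamma(x,t)=d_t(x,\gamma x),\qquad S_x(r)=\{\gamma\in\Gamma:\ell_\gamma(x,t)\leq r\},
\]
where the time is understood in the second notation. The displacement $\ell_\gamma$ is subadditive in $\gamma$. Since $\Gamma$ is abelian, it descends to a $2$-Lipschitz function on $M$. The set $S_x(r)$ is finite and symmetric, and its \emph{rank} is the dimension of its linear span. As $S_x(2\diam M)$ generates $\Gamma$,
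\begin{equation}\label{eq.gen}
\Gamma\text{ is generated by elements with }\max_x\ell_\gamma(x,t)\leq4\diam(M,g(t)).
\end{equation}

\begin{lemma}[Ilmanen--Knopf, Guth, Gromov]\label{lem.basic}
The following hold at every time.
\begin{enumerate}
\item[(i)] $\ell_\gamma\geq|\gamma|$ for all $\gamma\in\Gamma$. Moreover, $A(t)\leq V(t)$ and $V(t)\geq c$.
\item[(ii)] For every $s>0$ there is a point $x$ with $\vol B(x,s)\geq cs^n$.
\item[(iii)] If $S_x(r)$ has rank at least $k\geq1$, then each ball $B(x,s)$ contains at least $(s/(2kr))^k$ points of the orbit $\Gamma x$ with mutual distances greater than $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Evolve the equivariant lift $\hat f:\hM\to\RR^n$ by the heat equation. For each unit covector $\xi$, the function $u=\xi\circ\hat f$ satisfies $\Box|\nabla u|^2=-2|\nabla^2u|^2$ on $M$. So the evolving map stays $1$-Lipschitz, and all three claims follow.

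(ii) Guth \cite[Thm.~1]{Gu} proved that a complete $n$-manifold of filling radius at least $s$ contains an $s$-ball of volume at least $cs^n$. For $m\in\mathbb N$, the closed manifold $M_m=\hM/m\Gamma$ has a $1$-Lipschitz map of nonzero degree to $\RR^n/m\Gamma$, and hence to the round sphere of radius $m/2\pi$ in $\RR^{n+1}$. This map has a $\sqrt{n+1}$-Lipschitz extension $L^\infty(M_m)\to\RR^{n+1}$, so $M_m$ has filling radius at least $cm$. Take $m$ large and lift the ball to $\hM$.

(iii) Start with independent $\gamma_1,\dots,\gamma_k\in S_x(2r)$. If the group they generate contains some $0\neq\gamma\in S_x(r)$, replace by $2\gamma$ a generator that occurs in $\gamma$ with nonzero coefficient. The new generators are independent and lie in $S_x(2r)$. They generate a subgroup of the old group that omits $\gamma$. After finitely many steps the group meets $S_x(r)$ only in $0$. Now take the elements $\sum m_j\gamma_j$ with $0\leq m_j<s/(2kr)$.
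\end{proof}

Define the curvature radius
\[
\rho(x,t)=\sup\big\{r\leq\sqrt t/2\ :\ |\Rm|\leq r^{-2}\text{ on }B_t(x,r)\times[t-r^2,t]\big\}.
\]
It is $\Gamma$-invariant and $1$-Lipschitz in $x$. We call $x\in\hM$ \emph{$a$-regular} at time $t$ if both $\rho(x,t)$ and the injectivity radius of $\hM$ at $x$ are at least $a\sqrt t$. In that case the metric on $B_t(x,a\sqrt t)$ is uniformly equivalent to the Euclidean one in normal coordinates. By \cite{CGT}, if $r\leq\rho(x,t)$ and $\vol B_t(x,r)\geq\kappa r^n$, then the injectivity radius at $x$ is at least $c(\kappa)r$.

The next two results are scale invariant, so we may rescale the time in question to $1$.

\begin{lemma}\label{lem.bam}
For every $v>0$ there is $\kappa=\kappa(n,v)>0$ such that $\vol B_1(x,3)\geq v$ implies the following.
\begin{enumerate}
\item[(a)] If $y\in B_1(x,3)$ and $r\leq\rho(y,1)$, then $\vol B_1(y,r)\geq\kappa r^n$.
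\item[(b)] If $y\in B_1(x,3)$ and $S_y(\rho(y,1))$ has rank at least $n-1$, then $\rho(y,1)\geq\kappa$.
\item[(c)] At some time in $[1/2,1]$ there is a $\kappa$-regular point.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.basic}(i), the covering $\hM\to M_m$ is isometric on balls of any given radius when $m$ is large. So we may work on the closed manifold $M_m$, over the time interval $[0,1]$. Note that $R\geq-n$ on $[1/2,1]$.

We recall what we need from Bamler's theory. Let $\nu_{y,t;s}$ be the conjugate heat kernel measures, and let $\NN(y,t)=\NN_{y,t}(t-\frac12)$ be the pointed Nash entropy. By \cite[Prop.~5.2]{B2}, it bounds the entropy at smaller scales from below. Put $s_0=15/16$ and
\[
P(y)=P^*(y,1;\tfrac14)=\big\{(z,t):s_0\leq t\leq1,\ d_{W_1}^{g(s_0)}(\nu_{y,1;s_0},\nu_{z,t;s_0})<\tfrac14\big\}.
\]
Let $r_{\Rm}(z,t)$ be the supremum of all $r$ with $|\Rm|\leq r^{-2}$ on $B_t(z,r)\times([t-r^2,t+r^2]\cap[0,1])$. Then, for $t\in[s_0,1]$:
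\begin{enumerate}
\item[(1)] $\vol B_1(y,3)\leq Ce^{\NN(y,1)}$, and $\vol B_t(z,r)\geq ce^{\NN(z,t)}r^n$ for $r\leq\rho(z,t)$ \cite[Thms.~8.1, 6.1]{B2}.
\item[(2)] $\NN(z,t)\geq\NN(y,1)-C$ if $(z,t)\in P(y)$, or if $t=1$ and $d_1(y,z)\leq3$ \cite[Cor.~5.11]{B2}.
\item[(3)] $P(y)$ has spacetime volume at least $ce^{\NN(y,1)}$. It contains $B_1(z,cr)\times[1-c^2r^2,1]$ whenever $d_1(y,z)\leq\frac18$ and $r\leq\rho(z,1)$.
\item[(4)] If $\NN(y,1)\geq-Y$, then $\iint_{P(y)}r_{\Rm}^{-7/2}\,dV\,dt\leq C(Y)$ \cite[Thm.~2.28]{B3}.
\end{enumerate}
For the first part of (3), let $\tau$ be small and let $(z,1-\tau)$ be an $H_n$-center of $(y,1)$. The ball $B_{1-\tau}(z,\sqrt{2H_n\tau})$ has volume at least $ce^{\NN(y,1)}\tau^{n/2}$ by \cite[Thm.~6.2]{B2}, and it lies in $P(y)$ by the monotonicity of $d_{W_1}$ \cite[Lem.~2.7]{B2}. The second part follows from the same monotonicity and \cite[Prop.~9.5]{B2}, which gives $d^{g(t)}_{W_1}(\nu_{w,1;t},\delta_w)\leq C\sqrt{1-t}$ for $(w,t)$ in the stated cylinder.

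By (1) and (2), $\NN\geq-C(v)$ on $B_1(x,3)\times\{1\}$ and on $P(x)$. Then (1) gives (a). By (3) and (4), some point of $P(x)$ has $r_{\Rm}\geq c(v)$. Together with (1) and \cite{CGT}, this gives (c).

For (b), put $r=\rho(y,1)$; we may assume $r\leq1/100$. Lemma \ref{lem.basic}(iii) gives at least $cr^{1-n}$ points $y_j\in\Gamma y\cap B_1(y,\frac18)$ with mutual distances greater than $r$. The cylinders $P_j=B_1(y_j,cr)\times[1-c^2r^2,1]$ are disjoint and lie in $P(y)$. By (a), each has volume at least $c(v)r^{n+2}$.

We have $r_{\Rm}\leq10r$ on $P_j$. Otherwise the parabolic neighborhood in the definition of $r_{\Rm}$ would contain $B_1(y_j,2r)\times[1-4r^2,1]$, and then $\rho(y_j,1)\geq2r$. Hence (4) gives
\[
c(v)\,r^{1-n}\,r^{n+2}\,r^{-7/2}\leq C(v),
\]
that is, $r^{-1/2}\leq C(v)$.
\end{proof}

Consider the following condition at a time $t$:
\begin{equation}\tag{$\mathrm R_\delta$}
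S_x(\delta\sqrt t)\text{ has rank at least }n-1\text{ for every $\delta$-regular point }x.
\end{equation}

\begin{prop}[One regular point suffices]\label{prop.spread}
There is $a_0=a_0(n)>0$, and for each $a>0$ there is $\delta_0(a)>0$, with the following property. If at time $t$ some point is $a$-regular and $(\mathrm R_\delta)$ holds for some $\delta\leq\delta_0(a)$, then every point is $a_0$-regular at time $t$.
\end{prop}

\begin{proof}
Let $t=1$ and let $x$ be $a$-regular.

\emph{Step 1: There is $b=b(n,a)>0$ such that all points of $B(x,2)$ are $b$-regular if $\delta\leq b$.} Lemma \ref{lem.bam} applies with $v=ca^n$. Put $r_1=\frac12\min\{a,\kappa\}$. By part (a) and \cite{CGT}, there is $b\leq r_1$ such that every $y\in B(x,2)$ with $\rho(y,1)\geq r_1$ is $b$-regular. If $\rho<r_1$ somewhere in $B(x,2)$, then by continuity $\rho(y,1)=r_1$ for some $y\in B(x,2)$. This point is $\delta$-regular, so $S_y(r_1)$ has rank at least $n-1$. Part (b) gives $r_1\geq\kappa$, a contradiction.

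\emph{Step 2: $\vol B(x,3)\geq c$, with $c$ independent of $a$.} If $\diam M\leq2$, then $B(x,3)$ contains a translate of the unit ball from Lemma \ref{lem.basic}(ii). Otherwise there is a minimizing geodesic of length $1$ in $M$ starting at the image of $x$. On its lift choose at least $1/b$ points $x_k$, spaced a distance $b$ apart. Their orbits have mutual distances at least $b$.

Each $x_k$ is $b$-regular. By $(\mathrm R_\delta)$ and Lemma \ref{lem.basic}(iii), its orbit contains at least $cb^{1-n}$ points in $B(x_k,1)$ with mutual distances greater than $b$. Altogether, $B(x,3)$ contains at least $cb^{-n}$ disjoint balls of radius $b/2$, each of volume at least $cb^n$.

\emph{Step 3.} Apply Lemma \ref{lem.bam} again, now with the dimensional constant of Step 2 as $v$. For $y\in B(x,2)$, the set $S_y(\rho(y,1))$ has rank at least $n-1$, by Step 1 and $(\mathrm R_\delta)$. Parts (b) and (a) show that $y$ is $a_0$-regular, where $a_0$ depends only on $n$. Set $\delta_0(a)=\min\{b(n,a),b(n,a_0)\}$. We can then repeat the argument with any such $y$ in place of $x$. Since $\hM$ is connected, we reach every point.
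\end{proof}

We now bring in the hypothesis \eqref{eq.hyp}, always with $\eps\leq1$.

\begin{lemma}[Counting short elements]\label{lem.count}
There is $C_1=C_1(n)$ with the following property. Suppose that \eqref{eq.hyp} holds at time $t$, that $x$ is $a$-regular, and that $C_1\eps^{1/n}\sqrt t\leq r\leq a\sqrt t/10$. Put $D=\max\{|\gamma|:\gamma\in S_x(r)\}$. Then $D\geq1$,
\begin{equation}\label{eq.count}
\#S_x(r)\geq c\,\frac{r^2}{\eps t}\,D^{n-2},
\end{equation}
and $S_x(r)$ has rank at least $n-1$.
\end{lemma}

\begin{proof}
The projection of $B(x,s)$ to $M$ has multiplicity at most $\#S_x(2s)$. Taking $s=r/2$ gives $cr^n\leq\#S_x(r)\,\eps t^{n/2}$. So $S_x(r)\neq\{0\}$ if $C_1$ is large, and $1\leq D\leq r$ by Lemma \ref{lem.basic}(i). Comparing volumes in $B(x,5r)$, we see that a maximal subset of $S_x(4r)x$ with mutual distances greater than $r$ has at most $C$ points. Hence $\#S_x(4r)\leq C\,\#S_x(r)$.

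Choose $\gamma\in S_x(r)$ and a unit covector $\xi$ with $\xi(\gamma)=D$. Choose a closed form $\omega$ cohomologous to $f^*\xi$ with $\int_M|\omega|\leq2\eps t$. On $\hM$ we have $\omega=du$, where $u\circ\gamma=u+D$. Both $B(x,r)$ and $\gamma B(x,r)$ lie in $B(x,2r)$. With $\bar u$ the mean of $u$ over this ball, the Poincar\'e inequality gives
\[
cDr^n\leq\int_{B(x,2r)}|u-\bar u|\leq Cr\int_{B(x,2r)}|du|\leq Cr\,\#S_x(4r)\,\eps t .
\]
Since $r^{n-3}\geq D^{n-3}$, this proves \eqref{eq.count}.

If the rank were at most $n-2$, then $S_x(r)$ would be a $1$-separated subset of an $(n-2)$-dimensional ball of radius $D$. It would then have at most $(3D)^{n-2}$ elements. As $r^2/(\eps t)\geq C_1^2$, this contradicts \eqref{eq.count} for large $C_1$.
\end{proof}

The short elements just found may depend on $x$. The next lemma removes this dependence.

\begin{lemma}[Elements that are short everywhere]\label{lem.short}
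For every $\sigma>0$ there is $\eps=\eps(n,\sigma)>0$ with the following property. If \eqref{eq.hyp} holds at time $t$ and all points are $a_0$-regular, then there are linearly independent $\gamma_1,\dots,\gamma_{n-1}\in\Gamma$ with $\ell_{\gamma_j}(\cdot,t)\leq\sigma\sqrt t$ on $\hM$.
\end{lemma}

\begin{proof}
By \eqref{eq.gen} we may assume $\diam M\geq\sigma\sqrt t/4$. Put $\eta=\eps^{1/(4n)}$ and $r=\eta\sqrt t$. For small $\eps$, Lemma \ref{lem.count} applies at every point, with each of the radii $r$ and $\eta r$.

\emph{Step 1: If $\eps$ is small, then for every $x$ there are $\beta_1,\dots,\beta_{n-1}\in S_x(r)$ such that}
\begin{equation}\label{eq.cover}
S_x(2r)\subset S_x(r)+Q,\qquad Q=\Big\{\sum m_j\beta_j:m_j\in\ZZ,\ |m_j|\leq3n\Big\}.
\end{equation}
Take any sequence of pointed examples with $\eps\to0$, and rescale so that $r=1$. A subsequence of $(\hM,x,\Gamma)$ converges smoothly and equivariantly \cite{FY} to $(\RR^n,0,G)$. Here $G$ is a closed abelian group of orientation-preserving isometries. The quotient $\RR^n/G$ is noncompact, because $\diam M/r\to\infty$.

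By Lemma \ref{lem.basic}(iii), for every $p\in\RR^n$ and $s\in(0,1)$ the orbit $Gp$ has at least $cs^{1-n}$ points in $\bar B(p,1)$ with mutual distances at least $s$. So all orbits have dimension at least $n-1$.

Let $E$ be a minimal affine subspace invariant under the identity component $G_0$. For an element of $G_0$, the set of points of $E$ with least displacement is again an invariant affine subspace, so it equals $E$. Thus $G_0$ acts on $E$ by translations. Since $\dim E\geq n-1$ and $G_0$ is connected, $G_0$ is the group of translations of $\RR^n$ along a subspace of dimension at least $n-1$. Every element of $G$ commutes with $G_0$ and preserves orientation, so it is a translation too. By noncompactness of the quotient, $G$ is the translation group of a hyperplane.

Let $e_1,\dots,e_{n-1}$ be an orthonormal basis of this hyperplane, and choose $\beta_j\in\Gamma$ converging to the translation by $e_j/n$. Every vector of length at most $2$ in the hyperplane is within distance $1/2$ of some $\sum m_je_j/n$ with $|m_j|\leq3n$. So \eqref{eq.cover} holds far out in the subsequence, which proves Step 1.

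\emph{Step 2: The group $\Lambda$ generated by $S_x(r)$ has rank $n-1$, does not depend on $x$, and}
\begin{equation}\label{eq.convex}
\ell_\gamma(x,t)\leq6n^2r\qquad\text{for }\gamma\in\Lambda\cap\conv S_x(r).
\end{equation}
Write $S=S_x(r)$ and let $\Lambda_x$ be the group it generates. By \eqref{eq.cover}, $S+S\subset S+Q$. For $\gamma\in S$, induction gives $m\gamma\in S+(m-1)\conv Q$. Dividing by $m$ and letting $m\to\infty$ yields $S\subset\conv Q$. Since $S$ has rank at least $n-1$, the $\beta_j$ are independent and $\Lambda_x$ has rank $n-1$.

The same inclusion $S+S\subset S+Q$ shows that $\Lambda_x=S+\sum\ZZ\beta_j$. If $\gamma=\gamma'+\sum m_j\beta_j$ lies in $\conv S$, with $\gamma'\in S$, then $|m_j|\leq6n$. Subadditivity now gives the bound in \eqref{eq.convex}. Finally, if $d(x,y)\leq r/2$, then $S_y(r)\subset S_x(2r)\subset\Lambda_x$. So $\Lambda_x$ is locally constant in $x$.

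\emph{Step 3.} Let $\gamma_1,\dots,\gamma_{n-1}$ be independent vectors realizing the successive minima $1\leq\mu_1\leq\dots\leq\mu_{n-1}$ of $\Lambda$ in the Euclidean norm. By Minkowski's second theorem, $\det\Lambda\geq c\mu_{n-1}$. We claim that each $\gamma_j$ lies in $K=\conv S_x(r)$, for every $x$.

If not, the symmetric convex set $K$ lies in a slab of width $2\mu_{n-1}$ in the span of $\Lambda$. It also lies in the ball of radius $D$, with $D$ as in Lemma \ref{lem.count}. Hence $\vol_{n-1}K\leq C\mu_{n-1}D^{n-2}$. Blichfeldt's inequality \cite{Bl} for full-dimensional lattice polytopes gives
\[
\#S_x(r)\leq\#(K\cap\Lambda)\leq(n-1)!\,\frac{\vol_{n-1}K}{\det\Lambda}+n-1\leq CD^{n-2}.
\]
This contradicts \eqref{eq.count} for small $\eps$. Therefore \eqref{eq.convex} gives $\ell_{\gamma_j}\leq6n^2\eta\sqrt t\leq\sigma\sqrt t$ everywhere.
\end{proof}

\begin{lemma}[Short elements stay short]\label{lem.disp}
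For every $a>0$ there is $\sigma_0(a)>0$ with the following property. Suppose that all points are $a$-regular for $t\in[t_0,t_1]$, and that $\max\ell_\gamma(\cdot,t_0)\leq\sigma_0(a)\sqrt{t_0}$. Then $\max\ell_\gamma(\cdot,t)\leq2\max\ell_\gamma(\cdot,t_0)$ for $t\in[t_0,t_1]$.
\end{lemma}

\begin{proof}
Let $\gamma\neq0$, and put $\varphi=\ell_\gamma^2$ and $k=(a^2t)^{-1}$. As long as $k\varphi\leq c$, the displacement is below the injectivity radius, so $\varphi$ is smooth. Let $\alpha:[0,1]\to\hM$ be the minimizing geodesic from $x$ to $\gamma x$, and let $E_i$ be a parallel orthonormal frame along it. Let $J_i$ be the Jacobi field with $J_i(0)=E_i(0)$ and $J_i(1)=d\gamma(E_i(0))$. Put $q^2=\sum_i\int_0^1|J_i'|^2$, so that $|J_i-E_i|\leq q$.

We have $\partial_t\varphi=-2\int_0^1\Rc(\alpha',\alpha')$. Since $\gamma$ maps geodesics to geodesics, the second variation formula has no boundary terms, and
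\[
\Delta\varphi=2q^2-2\sum_i\int_0^1\Rm(J_i,\alpha',\alpha',J_i)\geq2q^2+\partial_t\varphi-Ck\varphi\,(q+q^2).
\]
For $k\varphi\leq c$ this gives $\Box\varphi\leq Ck^2\varphi^2$. By the maximum principle on $M$, the function $m(t)=\max\varphi(\cdot,t)$ satisfies $m'\leq Ca^{-4}m^2/t^2$. Thus
\[
\frac1{m(t)}\geq\frac1{m(t_0)}-\frac{C}{a^4t_0}\geq\frac1{2m(t_0)}
\]
if $\sigma_0$ is small. In particular the condition $k\varphi\leq c$ persists.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.III}]
By the doubling time estimate for the curvature and \cite{CGT}, there are $\mu,a_1>0$, depending only on $n$, with the following property. If all points are $a_0$-regular at time $t$, then the flow exists on $[t,(1+\mu)t]$ and all points are $a_1$-regular on this interval. Put $\sigma=\min\{\sigma_0(a_1),\frac12\delta_0(a_1),\frac12\}$.

By Lemma \ref{lem.basic}(ii) at time $T$ and Lemma \ref{lem.bam}(c), there is a $\kappa(n)$-regular point at some time $t_0\in[T/2,T]$. For small $\eps$, Lemma \ref{lem.count} gives $(\mathrm R_\delta)$ at time $t_0$ with $\delta=\delta_0(\kappa(n))$. By Proposition \ref{prop.spread}, all points are $a_0$-regular at time $t_0$. After decreasing $\eps$, Lemma \ref{lem.short} gives independent $\gamma_1,\dots,\gamma_{n-1}$ with $\ell_{\gamma_j}(\cdot,t_0)\leq\sigma\sqrt{t_0}$.

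Put $t_k=(1+\mu)^kt_0$, and suppose that all points are $a_0$-regular at the times $t_0,\dots,t_k$. Then the flow exists, and all points are $a_1$-regular, on $[t_0,t_{k+1}]$. Lemma \ref{lem.disp} gives $\ell_{\gamma_j}\leq2\sigma\sqrt{t_0}\leq\sqrt T$ on this interval. So $(\mathrm R_\delta)$ holds at time $t_{k+1}$ with $\delta=\delta_0(a_1)$. By Proposition \ref{prop.spread}, all points are $a_0$-regular at time $t_{k+1}$. The theorem follows by induction.
\end{proof}

\section{Global stability and its failure}\label{sec.3}

Theorem \ref{thm.III} controls $n-1$ directions. The last direction could still expand like $\sqrt t$, as it does on a Sol manifold. The following lemma will exclude this.

\begin{lemma}\label{lem.model}
Let $(X^n,g(\tau))$, $\tau\in(0,\infty)$, be a complete Ricci flow with $|\Rm|\leq C_0/\tau$. Suppose that $\RR^{n-1}$ acts on $X$ by isometries of every $g(\tau)$. Suppose also that the Gram matrix $h=(\langle Y_i,Y_j\rangle)$ of the generating Killing fields satisfies $I\leq h\leq C_0^2I$. Then the shape operator $B$ of the orbits satisfies
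\[
\tau|B|^2\leq\tfrac12-\eta\qquad\text{for some }\eta=\eta(n,C_0)>0.
\]
\end{lemma}

\begin{proof}
Let $N$ be a local unit normal to the orbits, so that $B=\nabla N$. Along each complete normal geodesic, $B$ is finite and solves the Riccati equation
\begin{equation}\label{eq.ricc}
\nabla_NB+B^2+\Rm(\cdot,N)N=0 .
\end{equation}
An eigenvalue of modulus greater than $\sqrt{C_0/\tau}$ would blow up at finite distance in one of the two directions. So $\tau|B|^2$ is bounded.

Since the $Y_i$ are commuting Killing fields, we have $\Delta Y_i=-\Rc(Y_i)$, $\nabla_NY_i=BY_i$ and $\nabla_{Y_j}Y_i=-\langle BY_i,Y_j\rangle N$. With $h'=N(h)$, it follows that
\begin{equation}\label{eq.h}
\Box h_{ij}=-2\langle\nabla Y_i,\nabla Y_j\rangle=-4\langle BY_i,BY_j\rangle=-(h'h^{-1}h')_{ij}.
\end{equation}
This is the harmonic map heat flow into the positive definite matrices with the metric $\frac14\tr(h^{-1}dh\,h^{-1}dh)$. Its energy density is $e=|B|^2$.

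In the Bochner formula for $e$, the Ricci term cancels against the variation of the metric. The curvature term of the target vanishes because $dh$ has rank at most one. Also $\nabla dh(Y,Z)=\langle BY,Z\rangle\,dh(N)$ for $Y,Z$ tangent to the orbits. Hence
\[
\Box e=-2|\nabla dh|^2\leq-2e^2 .
\]
By \eqref{eq.h} and $h\geq I$ we have $\Box\tr h\leq-4e$. So $z=\exp(\frac12\tr h)\geq1$ satisfies $\Box z\leq-2ez$. Choose $\eta=\eta(n,C_0)>0$ with $\eta z\leq\frac14$, and put $F=\tau e+\eta z$. Then
\[
\Box F\leq e\,(1-2F).
\]
Where $F>\frac12$ we have $\tau e>\frac14$. So $u=\sqrt\tau\,(F-\frac12)$ satisfies $\Box u\leq0$ wherever $u>0$. Since $F$ is bounded, $\sup|u(\cdot,\tau)|\to0$ as $\tau\to0$. The maximum principle for bounded functions on complete flows of bounded curvature gives $u\leq0$. Thus $\tau e\leq\frac12-\eta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.crit}]
We first reduce (a) to (b). Since $R\geq-n/(2t)$, the function $t^{-n/2}V(t)$ is nonincreasing. So (a) gives $V(t)\leq C\eps t$ on $[T/2,T]$. By Lemma \ref{lem.basic}(i) we have $A\leq V$ and $\eps T\geq c$, so $T\geq2$ for small $\eps$. Hence (b) holds with $C\eps$ in place of $\eps$.

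Now apply Theorem \ref{thm.III}. Let $\Lambda$ be the group generated by $\gamma_1,\dots,\gamma_{n-1}$, and let $W$ be its span. There is a constant $C_0$, depending on the flow, such that
\begin{equation}\label{eq.bilip}
|\Rm|\leq C_0/t,\qquad|\beta|\leq\ell_\beta(x,t)\leq C_0|\beta|\qquad(\beta\in\Lambda,\ x\in\hM,\ t\geq T).
\end{equation}
Put $L(t)=\min\{\ell_\gamma(x,t):x\in\hM,\ \gamma\in\Gamma\setminus W\}$.

\emph{Step 1: $\liminf_{t\to\infty}L(t)/\sqrt t=0$.} Suppose instead that $L(t)\geq\theta\sqrt t$ for some $\theta>0$ and all large $t$. The minimum $L(t)$ is the length of a closed geodesic in $M$. Its lift is a unit speed geodesic $\alpha:\RR\to\hM$ with $\alpha(s+L)=\gamma\alpha(s)$ for some $\gamma\notin W$. The upper forward derivative of $L$ is at most $-\int_0^L\Rc(\alpha',\alpha')$.

Since $L$ is not $O(t^p)$ for any $p<\frac12$, there are times $t_i\to\infty$ and such geodesics $\alpha_i$ for which the mean of $-t_i\Rc(\alpha_i',\alpha_i')$ over a period is at least $\frac12-o(1)$. Fix a large number $s_1$. By periodicity and averaging, we can shift the parameter so that the same bound holds for the mean over $[0,s_1\sqrt{t_i}]$.

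By Hamilton's compactness theorem, the flows $(\hM,t_i^{-1}g(t_i\tau),\alpha_i(0))$ subconverge to a complete flow $(X,g_\infty(\tau))$, $\tau\in(0,\infty)$. The geodesics subconverge to a unit speed geodesic $\alpha_\infty$ of $g_\infty(1)$ with
\begin{equation}\label{eq.mean}
-\frac1{s_1}\int_0^{s_1}\Rc(\alpha_\infty',\alpha_\infty')\geq\frac12 .
\end{equation}
For $w\in W$, choose elements of $\Lambda$ at uniformly bounded distance from $\sqrt{t_i}\,w$. By \eqref{eq.bilip} and Arzel\`a--Ascoli, they converge, along one subsequence for all $w$, to isometries $\Phi_w$ of every $g_\infty(\tau)$. The map $w\mapsto\Phi_w$ is a homomorphism, and
\[
|w|\leq d_\tau(p,\Phi_wp)\leq C_0|w|\qquad(p\in X).
\]
So Lemma \ref{lem.model} applies to this action of $W\cong\RR^{n-1}$.

For $\beta\in\Lambda$ and $0\leq s\leq L(t_i)$ we have $d(\alpha_i(0),\beta\alpha_i(s))\geq s$. Otherwise $\gamma+\beta\notin W$ would move $\alpha_i(0)$ by less than $L(t_i)$. Hence $\alpha_\infty|_{[0,\theta]}$ minimizes the distance between two orbits, and so $\alpha_\infty$ is everywhere normal to the orbits. The trace of \eqref{eq.ricc} reads $-\Rc(N,N)=N(\tr B)+|B|^2$. By Lemma \ref{lem.model}, the left side of \eqref{eq.mean} is therefore at most $C/s_1+\frac12-\eta$. As $\eta$ does not depend on $s_1$, this is a contradiction for large $s_1$.

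\emph{Step 2: All displacements stay bounded.} By Step 1 there are $t_i\to\infty$, points $x_i$ and radii $r_i=o(\sqrt{t_i})$ such that $S_{x_i}(r_i)$ has rank $n$ at time $t_i$. Pass to a smooth equivariant limit $(X,x,G)$ of $(\hM,t_i^{-1}g(t_i),x_i,\Gamma)$. By Lemma \ref{lem.basic}(iii), the closed orbit $Gx$ has dimension $n$, so it is all of $X$. Thus $\diam(M,g(t_i))=o(\sqrt{t_i})$ along a subsequence.

By \eqref{eq.gen}, at some late time Lemma \ref{lem.disp} applies to a generating set of $\Gamma$. So there is a constant $C_2$ such that
\begin{equation}\label{eq.all}
|\gamma|\leq\ell_\gamma(x,t)\leq C_2|\gamma|\qquad\text{for all }\gamma\in\Gamma,\ x\in\hM\text{ and all large }t.
\end{equation}

\emph{Step 3: Convergence.} By Theorem \ref{thm.III} and Shi's estimates, the unrescaled manifolds $(\hM,g(t),x)$ subconverge smoothly to Euclidean space as $t\to\infty$. The action of $\Gamma$ subconverges to an isometric action satisfying \eqref{eq.all}. A Euclidean isometry of bounded displacement is a translation, so $\Gamma$ acts as a lattice of translations. Hence, up to diffeomorphisms, a sequence of time slices of the flow on $M$ converges smoothly to a flat torus.

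By the local stability theorem for flat tori \cite{GIK}, a Ricci flow starting sufficiently $C^{2,\alpha}$-close to a flat torus converges exponentially to a flat metric. So the curvature of $g(t)$ decays exponentially, and by Shi's estimates so do all its derivatives. Integrating \eqref{eq.RF} shows that $g(t)$ itself converges exponentially in every $C^k$-norm.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
By Bieberbach's theorem a flat manifold is finitely covered by a torus, so it suffices to treat the general case. The two alternatives clearly exclude each other. Suppose that (ii) fails, so that $\inf_{t>0}V(t)/t=0$. This property is preserved when we lift the flow to the finite cover and normalize it. So condition (a) of Theorem \ref{thm.crit} holds for some $T$. The lifted flow converges exponentially to a flat metric, and hence so does $g(t)$.
\end{proof}

\begin{rem}
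Every normalized immortal flow on $T^3$ satisfies \eqref{eq.hyp} for large $t$. The second inequality follows from \cite[Thms.~1.1 and 1.4(b)]{B1}. For the first we use Hamilton's minimal surface argument \cite{Ham}. Represent a basis of $H_2(T^3;\ZZ)$ by least area incompressible tori \cite{SY}. By the Gauss equation and Gauss--Bonnet, each of their areas $\mathcal A$ satisfies $\mathcal A'\leq-\frac12\int R\leq\frac3{4t}\mathcal A$. Hence $A(t)=O(t^{3/4})$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{thm.fail}]
The product of a Calabi--Yau metric and a flat metric is Ricci-flat, so it has $\lambda=0$. A metric with $\lambda>0$ is conformal to one of positive scalar curvature, and $K3\times T^{n-4}$ has no such metric \cite{GL}. So the product metric is a global maximizer.

Let $Z$ be obtained from an elliptic K3 surface by one logarithmic transformation of order three. This is a simply connected K\"ahler surface that is homotopy equivalent to $K3$ \cite{Ko}. Its canonical class satisfies $3K_Z=2F$, where $F$ is the class of a fiber. Thus $K_Z$ is nef, $K_Z^2=0$, and $K_Z\cdot[\omega_0]>0$ for every K\"ahler form $\omega_0$.

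The K\"ahler--Ricci flow starting at $\omega_0$ exists as long as its class $[\omega_0]+4\pi t\,c_1(K_Z)$ is K\"ahler \cite{TZ}. So it is immortal, and its volume is an increasing affine function of $t$. The same holds for its product with a flat $T^{n-4}$.

By Wall's theorem \cite{Wa}, $Z$ and $K3$ are smoothly $h$-cobordant. Multiplying by $S^1$ gives a six-dimensional $h$-cobordism with fundamental group $\ZZ$. Since $\mathrm{Wh}(\ZZ)=0$, it is a product by the $s$-cobordism theorem. Therefore $Z\times T^{n-4}$ is diffeomorphic to $K3\times T^{n-4}$ for every $n\geq5$.
\end{proof}

\end{document}
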